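# Long-time asymptotics for the defocusing Manakov system with counterflow boundary conditions and nonlinear stage of the counterflow instability

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two plane waves with different wavenumbers form an unstable solution of the defocusing Manakov system, although each is stable on its own. The long-time evolution of generic compactly supported perturbations of this state is described, with no restriction on their size or on the discrete spectrum. First, a variational problem is shown to assign to each ray $x=\xi t$ a three-sheeted algebraic curve that depends only on the background. The minimizer is then shown to give the growth rates of the eigenfunctions of the Lax pair, and hence the weak limit of the intensity. On every ray, with at most one exception, all local limits of the solution are found to be finite-gap solutions belonging to this curve. For fast counterflow, it is also shown that the two components lock into a single scalar cnoidal wave in an explicit sector of the $xt$-plane.

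## 1. Introduction

This paper concerns the long-time behavior of the defocusing Manakov system
$$iq_t+q_{xx}-2\|q\|^2q=0,\qquad q=(q_1,q_2)^T,\quad (x,t)\in\mathbb R\times\mathbb R^+, \tag{1.1}$$
on the counterflow background
$$q^o_j=a_je^{i\beta_jx-i(\beta_j^2+2\rho)t},\qquad a_j>0,\quad \beta_1<\beta_2,\quad \rho=a_1^2+a_2^2 .$$
Throughout, the initial datum satisfies
$$(q-q^o)|_{t=0}\in C_c^\infty(\mathbb R),\qquad \mu:=\int_{\mathbb R}\big(q_1\bar q_2-q_1^o\bar q_2^o\big)\big|_{t=0}\,dx\neq0 . \tag{1.2}$$
The second condition is open and dense.

System (1.1) is an integrable model for two polarizations in an optical fiber and for binary Bose–Einstein condensates. The linear instability of $q^o$ was analyzed by Forest, McLaughlin, Muraki and Wright [8]; see also [6]. It has been observed in condensates [11] and in fibers [9], and it is linked to vector rogue waves [2]. Periodic waves and their modulation equations were studied by Kamchatnov [15]. Adriazola and Biondini [1] recently analyzed the genus-zero modulation equations and simulated perturbed counterflows. They note that even a general Whitham theory for (1.1) remains largely open.

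Rigorous long-time results have so far concerned backgrounds with a single wavenumber. For the scalar focusing NLS equation, Biondini and Mantzavinos [4] showed that localized perturbations produce a universal modulated elliptic wave. Zhang, Geng, Xue and Jia [21] extended this to the focusing Manakov system with parallel boundary conditions and no discrete spectrum; there the leading term is still scalar. For (1.1) with parallel boundary conditions, which are stable, see [3, 20]. To our knowledge, no long-time result was available for $\beta_1\ne\beta_2$, where the instability is caused by the coupling and the background curve is an irreducible three-sheeted cover. We treat this case here.

Let
$$\kappa(z)=z+\frac{a_1^2}{z-\beta_1}+\frac{a_2^2}{z-\beta_2},$$
and let $\Delta(k)$ be the monic quartic vanishing at the critical values of $\kappa$. Leaving aside the threshold between them, there are two regimes.

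- *Baseband:* $(\beta_2-\beta_1)^{2/3}<a_1^{2/3}+a_2^{2/3}$. The zeros of $\Delta$ are $k_1<k_2$, $E\in\mathbb C^+$ and $\bar E$. We set $G=(k_1,k_2)$.
- *Passband:* $(\beta_2-\beta_1)^{2/3}>a_1^{2/3}+a_2^{2/3}$. The zeros are $k_1<\dots<k_4$. We set $G=(k_1,k_2)\cup(k_3,k_4)$.

The set $D=\{z\in\mathbb C^-:\kappa(z)\in\mathbb C^+\}$ covers $\mathbb C^+$ twice. Let $\iota$ exchange the two points of each fiber. The curve $\gamma=\partial D\cap\mathbb C^-$ is mapped bijectively onto $G$, with inverse $z_g(k)$.

Call a real function $U\in H^1(D)$ *admissible* if it vanishes on $\partial D\cap\mathbb R$ and $U\cdot(U\circ\iota)=0$. For such $U$, let $f=U\circ z_g$ on $G$ and $f=0$ on $\mathbb R\setminus G$, let $S$ be the Poisson extension of $f$ to $\mathbb C^+$, and let $u(\kappa(z))=|U(z)|+|U(\iota z)|$. Define
$$\theta(k)=\xi k-k^2,\qquad \mathcal E_\xi(U)=\int_D|\nabla U|^2+3\int_{\mathbb C^+}|\nabla S|^2-2\int_G\theta'f\,dk .$$

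**Theorem 1 (Spectral curve).** *For each $\xi\in\mathbb R$, the functional $\mathcal E_\xi$ has an admissible minimizer. With $\sigma=2i\partial_kS$ and $Q=(2i\partial_ku)^2$, the functions $y_0=\theta'+2\sigma$ and $y_{1,2}=-\sigma\mp\sqrt Q$ are the roots of a cubic*
$$\mathcal C_\xi:\qquad \Delta(k)\,y^2(y-\xi+2k)=P_3(k)\,y+P_1(k),$$
*where $P_j$ is a real polynomial of degree at most $j$. Neither $f=f_\xi$ nor $\mathcal C_\xi$ depends on the choice of minimizer.*

**Theorem 2 (Mean intensity).** *The solution of (1.1)–(1.2) is global, and it is bounded on $\mathbb R\times\mathbb R^+$ together with all its derivatives. For all $\xi'<\xi''$,*
$$\lim_{t\to\infty}\frac1t\int_{\xi't}^{\xi''t}\|q(x,t)\|^2dx=\frac2\pi\int_G(f_{\xi''}-f_{\xi'})\,dk .$$

If $t_n\to\infty$ and $x_n/t_n\to\xi$, the translates $q(x_n+\cdot,t_n+\cdot)$ are therefore precompact in $C^\infty_{\rm loc}$. We call their limit points the *local limits on the ray $\xi$*. In the baseband regime, let $c=(k_1+k_2)/2$, $\lambda(k)=[(k-k_1)(k-k_2)]^{1/2}\sim k$, and
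$$\xi_*=\frac{\operatorname{Im}[(E+c)\lambda(E)-E^2]}{\operatorname{Im}[\lambda(E)-E]} .$$

**Theorem 3 (Finite-gap asymptotics).** *Let $\xi\in\mathbb R$, with $\xi\ne\xi_*$ in the baseband regime. Every local limit $\tilde q$ on the ray $\xi$ is a finite-gap solution with spectral curve $\mathcal C_\xi$. That is, if $\tilde X,\tilde T$ is the Lax pair (2.1) of $\tilde q$, there is a $3\times3$ matrix $Y(x,t,k)$ with eigenvalues $y_0,y_1,y_2$ such that*
$$Y_x=[\tilde X,Y],\qquad Y_t=[\tilde T,Y].$$
*The matrix $Y$ is rational in $k$, with poles of bounded order in a fixed finite set.*

As usual, finite-gap solutions in this sense may carry finitely many solitons or breathers.

In the passband regime, let $\omega_1=1+O(k^{-2})$ and $\omega_2=2k+O(k^{-2})$ be the functions of the form polynomial$/\sqrt\Delta$ whose integrals over both gaps vanish. Let $\xi_j=(\omega_2/\omega_1)(k_j)$.

**Theorem 4 (Explicit regions).**

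(i) *Let $z_{\min},z_{\max}$ be the extreme real critical points of $\kappa$. For $\xi\notin(2z_{\min},2z_{\max})$, every local limit equals $q^o$ up to a constant unitary matrix.*

(ii) *In the passband regime, $\xi_2<\xi_3$. For all but finitely many $\xi\in(\xi_2,\xi_3)$, every local limit is a constant unit vector times a scalar cnoidal wave $\psi$, with*
$$|\psi|^2=\frac{(k_4-k_3-k_2+k_1)^2}{16}+\frac{(k_4-k_3)(k_2-k_1)}4\,\mathrm{sn}^2\Big(\tfrac12\sqrt{(k_4-k_2)(k_3-k_1)}\,\big(x-x_0-\tfrac t2\textstyle\sum_j k_j\big)\Big).$$
*The squared elliptic modulus is $\frac{(k_4-k_3)(k_2-k_1)}{(k_4-k_2)(k_3-k_1)}$.*

(iii) *In the baseband regime, for small $|\xi-\xi_*|>0$, the curve $\mathcal C_\xi$ is irreducible of genus one. Its branch points are the zeros of $\Delta$ and a pair $\alpha(\xi),\bar\alpha(\xi)$, with $\alpha\to E$ as $\xi\to\xi_*$.*

Several ingredients of the proofs come from earlier work. Absorbing exponential growth into an Abelian integral is the $g$-function mechanism of [7], applied to modulational instability in [4]. Selecting the curve by minimization goes back to Lax and Levermore [16]. Admissible functions describe maps into a tree, and we use the convexity and Hopf differential arguments known for such maps [5, 10]. Differentiating eigenfunctions in $k$ comes from the isomonodromy method [13], and the normalization of three moving lines from Nevanlinna theory [12].

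The paper is arranged as follows. Section 2 contains the direct scattering theory. Theorems 1–4 are proved in Sections 3–6, respectively. Section 7 offers some final remarks, and two technical estimates are proved in the Appendix.

## 2. Direct scattering with counterflow boundary conditions

Equation (1.1) is the compatibility condition of $\Phi_x=X\Phi$, $\Phi_t=T\Phi$, where
$$X=\begin{pmatrix}-ik&q^\dagger\\ q&0\end{pmatrix},\qquad T=-kX+i\begin{pmatrix}\|q\|^2&-q_x^\dagger\\ q_x&-qq^\dagger\end{pmatrix}. \tag{2.1}$$
Components are numbered $0,1,2$. Let $J=\operatorname{diag}(-1,1,1)$ and $\langle v,w\rangle=v^\dagger Jw$. The words *positive, negative, null, orthogonal* and *dual* refer to this form. The solution with $\Phi(0,0,k)=I$ is entire in $k$, and
$$\det\Phi=e^{-i(kx-k^2t)},\qquad \Phi(\bar k)^\dagger J\Phi(k)=J. \tag{2.2}$$

**The background.** We have $\operatorname{Im}\kappa=\operatorname{Im}z\,(1-\sum a_j^2|z-\beta_j|^{-2})$. For $k\in\mathbb C^+$, the equation $\kappa(z)=k$ has one root $z_0\in\mathbb C^+$ and two roots $z,\iota z\in D$, as one sees for large $k$. The minimum of $\sum a_j^2(z-\beta_j)^{-2}$ on $(\beta_1,\beta_2)$ is $(a_1^{2/3}+a_2^{2/3})^3/(\beta_2-\beta_1)^2$, which gives the two regimes.

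In the baseband regime $\bar D$ is a topological disc, on which $\iota$ acts as a half-turn about the critical point $z_E$ over $E$. In the passband regime $D$ has two components $D_1,D_2$, exchanged by $\iota$, and the part of $\gamma$ bounding $D_j$ lies over the $j$th gap. For $k\in G$ we have $z_0=\bar z_g$, and $\iota z_g$ is real.

**Jost solutions.** For $k=\kappa(z)$ and $t=0$, the background equation has the solution
$$e^{-izx}\Big(1,\frac{iq_1^o}{z-\beta_1},\frac{iq^o_2}{z-\beta_2}\Big)^T.$$
Let $e_\pm(z)$ be the value at $x=0$ of the solution of the perturbed equation that equals this one near $x=\pm\infty$. By (1.2), $e_\pm$ is holomorphic for $z\neq\beta_1,\beta_2$. Evaluating near $x=\pm\infty$ gives, whenever $\kappa(z)=\kappa(z')$,
$$\langle e_\pm(\bar z),e_\pm(z')\rangle=0\quad(z'\ne z),\qquad \langle e_\pm(\bar z),e_\pm(z)\rangle=-\kappa'(z). \tag{2.3}$$

For $k\in\mathbb C^+$, the solutions decaying at $-\infty$ and at $+\infty$ have initial values in
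$$W_0=\mathbb Ce_-(z_0),\qquad W=\operatorname{span}\{e_+(z),e_+(\iota z)\},$$
respectively, with the obvious limit at $E$. Since $\partial_x\langle\psi,\psi\rangle=-2\operatorname{Im}k\,|\psi_0|^2$, the line $\Phi W_0$ is negative and the plane $\Phi W$ is positive for all $(x,t)$. By (2.3), this remains true for real $k\notin\bar G$. For $k\in G$, the line $W_0$ is null, and $W$ is semidefinite with null line $\mathbb Ce_+(z_g)$.

We may therefore write $\Phi W_0=\mathbb C(1,m_-)$ and $\Phi W=\{(m_+v,v):v\in\mathbb C^2\}$, with $|m_\pm|<1$ in $\mathbb C^+$. Define a scalar $A_0$ and a $2\times 2$ matrix $A$ by
$$\Phi\,M(0,0)=M(x,t)\operatorname{diag}\big(e^{-i(kx-k^2t)}A_0,A\big),\qquad M=\begin{pmatrix}1&m_+\\ m_-&I\end{pmatrix}. \tag{2.4}$$
Let $\Pi^W$ be the projection onto $\Phi W_0$ along $\Phi W$, and let
$$g=2\Pi^W_{00}-1=\frac{1+m_+m_-}{1-m_+m_-}.$$
Then $\operatorname{Re}g>0$ and $\|\Pi^W\|+\|M^{-1}\|\le C|1+g|$. In $\mathbb C^-$ we set $\Pi^W(k)=J\Pi^W(\bar k)^\dagger J$ and $g(k)=\overline{g(\bar k)}$.

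**Lemma 2.1 (Uniform estimates).** *The solution $q$ is global and bounded together with all its derivatives. The following hold uniformly in $(x,t)$.*

(a) *For $\operatorname{Im}k\ge1$, we have $m_-=iq/k+O(k^{-2})$ and $m_+=-iq^\dagger/k+O(k^{-2})$. Moreover, $\log|A_0^{\pm1}|$ and $\log\|A^{\pm1}\|$ are at most $C(|x|+t)/|k|$.*

(b) *$|g(i)|\le C$. Hence $|g|\le C(1+|k|^2)/|\operatorname{Im}k|$ and $\int_{\mathbb R}\operatorname{Re}g\,(1+k^2)^{-1}dk\le C$.*

(c) *For some $r$ and all real $k\notin\bar G$, we have $\|\Phi^{\pm1}\|^2\le C(1+|\Delta(k)|^{-r})\operatorname{Re}g$.*

*For $(x,t)$ in a bounded set, (a) also holds for all large $k$ with $\operatorname{Im}k\ge0$, and at $t=0$ for all large $k$ with $\operatorname{Im}k\ge-1$.*

The proof is in the Appendix.

**The four Jost lines.** For $z\in D$, define two lines in $W(\kappa(z))$:
$$\ell_+(z)=\mathbb Ce_+(z),\qquad \ell_-(z)=\{v\in W:\langle e_-(\bar z),v\rangle=0\}.$$
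By (2.3), for $z\ne z_E$ the functionals $\langle e_-(\bar z),\cdot\rangle$ and $\langle e_-(\overline{\iota z}),\cdot\rangle$ span the annihilator of $W_0$, so they are independent on $W$. Thus $\ell_\pm(z)\ne\ell_\pm(\iota z)$, except for a first-order coincidence at $z_E$.

Near each finite point of $\overline{\mathbb C^+}$, these lines extend holomorphically in $k$, or in $(k-p)^{1/2}$ at a zero $p$ of $\Delta$. On $G$, the line $\ell_+(z_g)$ is the null line of $W$. Also $\ell_-(z_g)=W\cap W_0^\perp$, except at the finitely many points where $W_0\subset W$.

**Lemma 2.2.** *The four lines $\ell_\pm(z),\ell_\pm(\iota z)$ are distinct for all but finitely many $k\in\overline{\mathbb C^+}$. For large $k$ with $\operatorname{Im}k\ge-1$, their mutual angles are at least $C^{-1}|k|^{-1}$.*

*Proof.* Let $z_j=\beta_j+a_j^2/k+\dots$. Consider the solutions at $t=0$ issuing from $\ell_+(z_2)$ and $\ell_-(z_1)$. For both, the ratio $\psi_1/\psi_2$ equals
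$$\frac{q_1^o\bar q_2^o}{k(\beta_2-\beta_1)}+O(k^{-2}),$$
to the right of the perturbation for the first and to its left for the second. By Lemma 2.1, the ratio satisfies $\partial_x(\psi_1/\psi_2)=-iq_1\bar q_2/k+O(k^{-2})$. The two ratios at $x=0$ thus differ by $i\mu/k+O(k^{-2})$.

The same computation with $\psi_2/\psi_1$ separates $\ell_+(z_1)$ from $\ell_-(z_2)$. The two pairs tend to different coordinate axes. This proves the second assertion, and the first follows by analyticity. ∎

## 3. The spectral curve: proof of Theorem 1

We write $\partial_\perp=\partial/\partial\operatorname{Im}k$ and $[b]_+=\max(b,0)$. By conformal invariance, $\int_D|\nabla U|^2=\int_{\mathbb C^+}|\nabla u|^2$.

**Existence and convexity.** The functional is coercive and the constraint survives a.e. convergence, so a minimizer $U$ exists. A small bump near a point of $\gamma$ has negative energy if its sign is chosen suitably. Hence $f\not\equiv0$ and $Q\not\equiv0$.

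Given another admissible $\hat U$, put
$$b_\pm=\pm(U+\hat U)-|U\circ\iota|-|\hat U\circ\iota|,\qquad U^*=\tfrac12\big([b_+]_+-[b_-]_+\big).$$
Any two of the four numbers $b_\pm(z),b_\pm(\iota z)$ have nonpositive sum. It follows that $U^*$ is admissible, that $f^*=(f+\hat f)/2$, and that $|\nabla u^*|\le(|\nabla u|+|\nabla\hat u|)/2$. The inequality $\mathcal E_\xi(U)\le\mathcal E_\xi(U^*)$ then gives
$$\tfrac32\|\nabla(S-\hat S)\|_2^2\le\mathcal E_\xi(\hat U)-\mathcal E_\xi(U). \tag{3.1}$$
Thus $f_\xi$ is unique. Adding (3.1) for two values of $\xi$ shows that $\xi\mapsto f_\xi$ is Lipschitz in $H^{1/2}$.

**Inner variations.** Let $\eta$ be smooth, real on $\mathbb R$, and compactly supported away from the zeros of $\Delta$. The diffeomorphism $\varphi_\varepsilon=k+\varepsilon\eta$ lifts to $D$ and preserves admissibility. Insert $u\circ\varphi_\varepsilon$, $S\circ\varphi_\varepsilon$ and $f\circ\varphi_\varepsilon$ in $\mathcal E_\xi$. After a change of variables, the result is seen to be smooth in $\varepsilon$. It dominates the energy of the competitor, and so it is minimal at $\varepsilon=0$. Its derivative there gives
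$$\operatorname{Re}\int_{\mathbb C^+}R\,\partial_{\bar k}\eta=0,\qquad R:=Q+3\sigma^2+2\theta'\sigma .$$
By Weyl's lemma and reflection, $R$ extends holomorphically to $\{\Delta\neq0\}$ and is real on $\mathbb R$. Being locally integrable, it has at most simple poles.

Since the first derivative vanishes, (3.1) also gives $\|f\circ\varphi_\varepsilon-f\|_{H^{1/2}}\le C\varepsilon$. Hence $f'\in H^{1/2}_{\rm loc}(G)$. Near each point of $G$, therefore, $\sigma$ lies in every Hardy class of finite exponent. As $|\nabla u|^2=|Q|$, the function $U$ is continuous up to the boundary, except possibly over the endpoints of $G$ and over $\infty$.

**The zero set.** Where $U\ne0$ it can be varied freely, so it is harmonic there. Hence $u$ is subharmonic. On a simply connected subset of $\mathbb C^+$ free of zeros and poles of $Q$, let $h'=\sqrt Q$. Then $\nabla u=\pm\nabla\operatorname{Im}h$ a.e. Locally, $u$ is thus a convex function of $\operatorname{Im}h$ with slopes $\pm1$, and a corner can occur only where $u=0$. For a suitable constant of integration,
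$$u=|\operatorname{Im}h|. \tag{3.2}$$
So $\Gamma=\{k\in\mathbb C^+:u=0\}$ consists of analytic arcs, and $Q\ge0$ on $\mathbb R\setminus\bar G$.

Near a point of $G$ where $f\ne0$, free variations give
$$\partial_\perp\big(U(z_g)+3S\big)+\theta'=0. \tag{3.3}$$
Since also $U(z_g)=S$ on $G$, both functions extend harmonically across the axis. Up to order, $y_1$ and $y_2$ are $-\sigma\mp2i\partial_kU(z_g)$. On the axis the first of these equals $\bar y_0$, by (3.3), and the second is real.

**The cubic.** The symmetric functions of the $y_j$ are $\theta'$, $-R$ and $e_3=y_0(\sigma^2-Q)$. On $\{f\neq0\}$, the function $e_3$ is real by the last paragraph. On $\{f=0\}$ we have $\operatorname{Im}\sigma=f'=0$ a.e., so $\sigma$, $Q$ and $e_3$ are real a.e. Since $e_3$ is locally in the Hardy class $H^1$, it extends by reflection to $\{\Delta\ne0\}$. Its singularities are poles, because $|\sigma|\le C/|\operatorname{Im}k|$.

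The pole at $E$ is at most simple. On $\mathbb R\setminus\bar G$ the roots are real and $\sum y_j^2=\theta'^2+2R$. So $e_3=O(|k-k_j|^{-3/2})$ there, and the poles at the $k_j$ are at most simple as well. At infinity, $\sigma=O(k^{-2})$. The function $Q$ is integrable and nonnegative on both real half-lines, so $Q=O(k^{-4})$. Hence $P_3=\Delta R$ and $P_1=\Delta e_3$ are polynomials of the stated degrees.

Finally, $f$ determines $y_0$. Where $f\ne0$, this determines the other roots, which are $\bar y_0$ and $\theta'-y_0-\bar y_0$. This establishes Theorem 1. ∎

We record two consequences for later use.

**Voids.** Since $\sigma$ and $Q$ are algebraic, $U$ is continuous on $\bar D$, and $\{f\neq0\}$ is a finite union of intervals. An interval of $G$ on which $f\equiv0$ is called a *void*. By (3.2), $Q\geq0$ on voids. Let
$$F=(y_0-y_1)(y_0-y_2)=(3\sigma+\theta')^2-Q,$$
so that $F\sim4k^2$ at infinity.

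Just above a point of a void where $Q\ne0$, exactly one of $U(z_g)$ and $U(\iota z_g)$ is nonzero. If it were $U(z_g)$, then (3.3) would hold, and $F$ would vanish on an interval. So it is $U(\iota z_g)$. For a bump $\eta\ge0$, replace $|U(\iota z_g)|$ by $[u-\varepsilon\eta]_+$ and $U(z_g)$ by $\pm[\varepsilon\eta-u]_+$. The first variation gives $|3\sigma+\theta'|\le\partial_\perp u$, that is, $F\le0$.

Where $f\neq0$, we have $\operatorname{Re}F=-2(\operatorname{Im}y_0)^2$, and the real root is equidistant from $y_0$ and $\bar y_0$. Altogether,
$$\operatorname{Re}F\le0\quad\text{and}\quad|F|\le8|Q|\qquad\text{on }G. \tag{3.4}$$

**The scalar problem.** For any admissible $U$, the function $\tilde u(\kappa(z))=U(z)+U(\iota z)$ has boundary value $f$ and the same Dirichlet integral as $U$. Hence
$$\mathcal E_\xi(U)\ge4\int_{\mathbb C^+}|\nabla S|^2-2\int_G\theta'f\,dk, \tag{3.5}$$
with equality if $\tilde u=S$. The unique minimizer $S^{\rm sc}$ of the right-hand side is characterized by $4\partial_\perp S+\theta'=0$ on $G$. In the baseband regime,
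$$4S^{\rm sc}=\operatorname{Im}[(\xi-c-k)\lambda-\theta].$$
Since $\operatorname{Im}(\lambda-k)>0$ in $\mathbb C^+$, we have $S^{\rm sc}(E)=0$ exactly when $\xi=\xi_*$.

## 4. The growth of the eigenfunctions: proof of Theorem 2

Fix $\xi$, a minimizer $U$, and sequences with $t_n\to\infty$ and $x_n/t_n\to\xi$. Write $\Phi_n(k)=\Phi(x_n,t_n,k)$.

**Labels and exponents.** Over each $k\in\mathbb C^+\setminus\Gamma$ there is exactly one $z$ with $U(z)\ne0$. The *label* $\ell(k)$ is $\ell_+(z)$ if $U(z)>0$, and $\ell_-(z)$ if $U(z)<0$. The labels on the two sides of an arc of $\Gamma$ are different. Otherwise $U$ could be varied freely across the arc and $u$ would be harmonic, contrary to (3.2).

Choose $w_0\in W_0$, $w_1\in\ell(k)$ and $w_2\in W\setminus\ell(k)$. Assign to these vectors the exponents
$$\phi_0=\operatorname{Im}\theta+2S,\qquad\phi_1=-S-u,\qquad\phi_2=-S+u,$$
and set $\nu_k(\sum c_jw_j)=\max\{\phi_j:c_j\ne0\}$. Define $\nu_{\bar k}$ in the same way from the dual basis and the exponents $-\phi_j(k)$.

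A *chart* is a disc carrying a holomorphic basis $v_0,v_1,v_2$ and holomorphic functions $h_j$ such that the $h_j'$ are the roots of $\mathcal C_\xi$ and, for a.e. $k$,
$$\nu_k\Big(\sum c_jv_j\Big)=\max\{\operatorname{Im}h_j:c_j\ne0\}.$$

Let $\Sigma$ consist of the following points and their conjugates:

- the zeros of $\Delta$ and of the discriminant $4QF^2$;
- the endpoints of the components of $\{f\ne0\}$;
- the points where two Jost lines coincide or $W_0\subset W$.

This set is finite.

**Lemma 4.1.** *Every point outside $\Sigma$, and every point of $G$ where $f\ne0$, is the center of a chart.*

*Proof.* In $\mathbb C^+\setminus\Gamma$, take $v_j=w_j$. At a point of $\Gamma\setminus\Sigma$, take $v_0\in W_0$ and let $v_1,v_2$ span the two adjacent labels. By (3.2) their exponents are $-S\mp\operatorname{Im}h$, which are harmonic. Points of $\mathbb C^-$ follow by duality.

At a real point where $f\ne0$, the exponents $2f,0,-2f$ are distinct. So $\nu_k$ is determined by the exponents and by the flag of its sublevel sets. In the upper half-disc this flag is $\ell_+(z_g)\subset W$ if $f>0$, and $W_0\subset\ker\langle e_-(\bar z_g),\cdot\rangle$ if $f<0$. It is analytic across the axis, where it consists of a null line and its orthogonal complement. Its continuation is therefore the flag of the lower half-disc. By (3.3), the exponents continue accordingly. Any holomorphic basis of the flag gives a chart.

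At a real point outside $\Sigma$ where $f=0$, the roots are real and distinct, and $\phi_j=\operatorname{Im}h_j$ with $h_j$ real on the axis. The order of the exponents is constant in a small upper half-disc, and the flag there is analytic across the axis. We claim that both its members are nondegenerate on the axis.

- Off $\bar G$, they are among $W_0$, $\ell$, $W$ and $W_0+\ell$, so the claim is clear.
- On a void, $F<0$, so $y_0$ is the middle root and the flag is $\ell\subset\ell+W_0$. The label is one of $\ell_\pm(\iota z_g)$. It differs from $\ell_+(z_g)$, so it is positive. It differs from $\ell_-(z_g)$, so it is not orthogonal to the null line $W_0$.

The Gram–Schmidt process now gives an analytic basis of the flag, orthonormal on the axis. In each case the vector $v_0$ with exponent $\phi_0$ is the negative one. The basis is self-dual up to signs, so it serves in both half-discs. ∎

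We call charts of this last type *orthonormal*.

**Lemma 4.2 (Growth rates).** *In every chart, $t_n^{-1}\log|\Phi_nv_j|\to\operatorname{Im}h_j$ locally uniformly.*

*Proof.* For a.e. $k$, define
$$\mathcal N(k)=\sup_{v\ne0}\Big(\limsup_n t_n^{-1}\log|\Phi_nv|-\nu_k(v)\Big).$$
In a chart, the supremum is attained at one of the $v_j$. The functions $t_n^{-1}\log|\Phi_nv_j|-\operatorname{Im}h_j$ are subharmonic, and $\log\|\Phi_n\|\le Ct_n(1+|k|^2)$ because $q$ and $q_x$ are bounded. The upper limit of subharmonic functions that are locally bounded above agrees a.e. with its regularization, which is subharmonic [17, §3.4]. So $\mathcal N$ agrees a.e. with a subharmonic function on $\mathbb C\setminus\Sigma$, bounded above by $C(1+|k|^2)$. This function extends across the finite set $\Sigma$.

For $|\operatorname{Im}k|\ge1$, relations (2.2), (2.4), Lemma 2.1 and $|S|+u=O(1/|k|)$ give $\mathcal N\le C/|k|$. By the Phragmén–Lindelöf principle in a strip, $\mathcal N$ is bounded above in $\mathbb C$. It is therefore constant, and the constant is at most $0$.

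Hartogs' lemma [17, §3.4] makes the upper bounds locally uniform. The lower bounds follow from Hadamard's inequality, (2.2) and $\sum\operatorname{Im}h_j=\operatorname{Im}\theta$. ∎

**The weak limit.** Let $K$ be large and apply Lemma 4.2 to $v_0\in W_0$ at $k=iK$. Taking determinants in (2.4), we obtain
$$t^{-1}\log|\det A(\xi t,t,iK)|\to-2S_\xi(iK)=-\frac2{\pi K}\int_Gf_\xi\,dk+O(K^{-2}).$$
On the other hand, $A_x=qm_+A$. By Lemma 2.1(a),
$$\partial_x\log|\det A|=-\|q\|^2/K+O(K^{-2}),$$
uniformly in $(x,t)$. Integrate from $\xi't$ to $\xi''t$, multiply by $K/t$, and let first $t$ and then $K$ tend to infinity. Together with Lemma 2.1, this establishes Theorem 2. ∎

## 5. The local limits: proof of Theorem 3

The charts provide a candidate for $Y$ away from $\Sigma\cup\{\infty\}$. To pass through these points we use the fact that any three lines in a plane can be made constant by a change of basis. We first show that three lines always suffice.

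**The structure of the minimizer.** The components of $\{U\ne0\}\subset D$ are called *cells*. Their images under $\iota$ are called *mirror cells*, and carry the same signs. All these regions are disjoint. The four kinds of region that may contain $z$ correspond to the four possible labels at $\kappa(z)$. A region is *adjacent* to the points of its closure. By the maximum principle, each cell reaches $\gamma$ at a point where $U\ne0$.

**Lemma 5.1.** *Suppose that $\xi\ne\xi_*$ in the baseband regime. Then:*

(a) *no point of $\bar D$ is adjacent to regions of all four kinds;*

(b) *no point of $\bar\gamma$ is adjacent to mirror cells of both signs.*

*Proof.* *Step 1: counting.* Extend $F$ to $\mathbb C\setminus\bar G$ by reflection. By (3.4) and the argument principle, the number $d$ of solutions of $F=s$ is the same for all $s>0$. Call an endpoint of $G$ *hard* if $\sigma$ is unbounded there. By the Puiseux expansion, $f\neq0$ just inside a hard endpoint, and $f$ has the sign that $\sigma$ has just outside.

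For large $s$ there are two solutions near infinity. There is one near each of $E,\bar E$ if $Q$ has a pole at $E$. Since $F=O(|k-k_j|^{-1})$, there is at most one near each endpoint. By symmetry, such a solution is real, and since $Q\ge0$ off $\bar G$, the endpoint must be hard. Hence
$$d\le2+2\cdot\mathbf 1_{\{Q\text{ has a pole at }E\}}+\#\{\text{hard endpoints}\}\le6. \tag{5.1}$$

Now let $s$ be small. Near a zero $p\in G$ of $F$ of order $\tau$, the image of the upper half-disc is asymptotically a sector of angle $\pi\tau$ with edges in $\{\operatorname{Re}F\le0\}$. If $\tau>1$, this gives a solution in $\mathbb C^+$, and so contributes at least $2$ to $d$. In the same way, a zero of order at least $2$ at an endpoint contributes at least $2$.

Let $z_g(p)$ be a point where $|U|$ attains its maximum over a given cell. Then $f'(p)=0$, and Hopf's lemma gives $\partial_\perp|U|<0$ there. Near $p$,
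$$F=-8i\,\big(\partial_\perp U(z_g(p))+o(1)\big)f'(k).$$
So either $p$ is a multiple zero of $F$, or $F(p+i\varepsilon)/\varepsilon$ has a positive limit. In both cases $p$ contributes at least $2$. Distinct cells give distinct points, so the number $N$ of cells satisfies
$$2N\le d\le6 .$$

*Step 2: proof of (b).* Suppose that two mirror cells are adjacent to $z\in\bar\gamma$. Then $u$ is positive in two sectors at $\kappa(z)$ and vanishes on their sides. By (3.2), each has angle $\pi/(1+\frac12\operatorname{ord}Q)$. So $Q$ vanishes to order at least $2$, and by (3.4) so does $F$. Since $f(\kappa(z))=0$, this zero was not counted above, and $2N+2\le d$. Hence $N=2$ and all endpoints are hard. In particular, $z\in\gamma$.

In the passband regime this is impossible. Both cells lie in one component of $D$, so $f\equiv0$ on the other gap.

In the baseband regime we use the following observation.

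($*$) *If $N=2$, both endpoints are hard, and a mirror cell is adjacent to $z\in\gamma$, then no point other than $z$ is adjacent to both cells.*

Indeed, a crosscut inside that mirror cell from $z$ to $\iota\gamma$ separates the two ends of $\gamma$, and a cell approaches each end. In our situation both cells are adjacent to $\iota z$, contrary to ($*$).

*Step 3: proof of (a) at $z\ne z_E$.* Suppose $z$ is adjacent to $\mathcal A,\mathcal B,\iota\mathcal A',\iota\mathcal B'$, where $\mathcal A,\mathcal A'$ are positive cells and $\mathcal B,\mathcal B'$ are negative cells. In the passband regime these cells are distinct, contrary to $N\le3$.

In the baseband regime we may assume that $\mathcal A=\mathcal A'$, the other sign being analogous. If also $\mathcal B=\mathcal B'$, then each of $\mathcal A,\mathcal B,\iota\mathcal A$ can be joined to $z$, to $\iota z$ and to a point outside $\bar D$. This would embed the graph $K_{3,3}$ in the plane.

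So $N=3$ and $d=6$. Both endpoints are then hard. Moreover, $F$ has no zero on $\mathbb R\setminus\bar G$, since such a zero would add to $d$. Therefore $3\sigma+\theta'$ is positive to the left of $G$ and negative to its right, and $f$ has opposite signs near the two endpoints. In particular, $\mathcal A$ approaches one end of $\gamma$.

Choose points $a,b,b'$ at which $\mathcal A,\mathcal B,\mathcal B'$ reach $\gamma$, with $a$ close to that end. After exchanging $z$ and $\iota z$ if necessary, they occur in this order. Join $b$ to $\iota b'$ through $\mathcal B\cup\{z\}\cup\iota\mathcal B'$, and join $a$ to $b'$ through $\mathcal A\cup\{\iota z\}\cup\mathcal B'$. These arcs are disjoint and their endpoints interlace, which is impossible.

*Step 4: proof of (a) at $z_E$.* Suppose four regions meet at $z_E$. By (3.2), $Q$ has no pole at $E$. By (5.1), $N=2$ and both endpoints are hard. Both cells are adjacent to $z_E$, so ($*$) shows that there are no voids.

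Neither cell shares a boundary arc with its own mirror image. Otherwise we could join $a$ to $\iota a$ through that arc, and $b$ to $\iota b$ through $z_E$ using the other cell, obtaining disjoint arcs with interlacing endpoints. Thus $\tilde u$ changes sign across every arc of $\Gamma$. By (3.2) it is harmonic, so $\tilde u=S$. Now (3.3) gives $S=S^{\rm sc}$. Since $u(E)=0$, it follows that $\xi=\xi_*$. ∎

**The approximate Lax matrix.** We use the charts of Lemma 4.1 centered outside $\Sigma$, shrinking them when convenient. Let $v_j^*$ be the rows of $(v_0,v_1,v_2)^{-1}$, and define
$$\Pi_{ij}=\Phi_nv_iv_j^*\Phi_n^{-1},\qquad Y_n=\sum_jh_j'\,\Pi_{jj}.$$
Lemma 4.2 and Cramer's rule give
$$\|\Pi_{ij}\|\le\exp\big(t_n\operatorname{Im}(h_i-h_j)+o(t_n)\big). \tag{5.2}$$

On the overlap of two charts, the functions $\operatorname{Im}h_j$ agree after relabeling. An off-diagonal entry $(i,j)$ of the transition matrix vanishes identically unless $\operatorname{Im}h_i\le\operatorname{Im}h_j$ throughout the overlap. In that case the inequality is strict, by the maximum principle. So the two definitions of $Y_n$ differ by an exponentially small term, locally uniformly.

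**Lemma 5.2.** *Near the center of an orthonormal chart, the following are bounded uniformly in $n$: the matrix $\Pi_{00}$; each $\Pi_{ij}$ on the half-disc where $\operatorname{Im}h_i<\operatorname{Im}h_j$; and all $\Pi_{ij}$ on the real axis.*

The proof is in the Appendix.

In the other charts, one of the $\Pi_{jj}$ equals $\Pi^W$ at each nonreal point, up to an exponentially small term. This is because $\Pi^W(0,0,k)$ preserves the sublevel sets of $\nu_k$. In every chart, two of the $\Pi_{jj}$ are linear combinations of $I$, $Y_n$ and the third. Therefore
$$\sum_j\|\Pi_{jj}\|\le C\big(1+\|Y_n\|+|g(x_n,t_n,k)|\big). \tag{5.3}$$

**Removal of the singular points.** Let $\operatorname{cap}$ denote analytic capacity. We need three facts, the first two of which are due to Tolsa [18], [19, Chs. 4 and 6].

1. For Borel sets, $\operatorname{cap}(\bigcup K_i)\le C\sum\operatorname{cap}K_i$.
2. For a finite complex measure $\varpi$ and $\delta>0$, the set of $k\notin\operatorname{supp}\varpi$ where $|\int(s-k)^{-1}d\varpi(s)|>\delta$ has capacity at most $C\|\varpi\|/\delta$.
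3. A continuum $K$ satisfies $\operatorname{cap}K\ge\frac14\operatorname{diam}K$.

Call a sequence of functions $\epsilon_n$ *negligible* if $\operatorname{cap}\{k\notin\mathbb R:|\epsilon_n|>\delta\}\to0$ for each $\delta>0$. Finite sums of negligible sequences are negligible. By Lemma 2.1(b) and the Herglotz formula, $g$ is locally a bounded function plus the Cauchy transform of a measure of bounded mass. Hence multiplication by $g(x_n,t_n,\cdot)$ preserves negligibility.

**Lemma 5.3.** *Let $p\in\Sigma\cup\{\infty\}$. There are a disc $B_p$ about $p$ and matrices $Z_n$, holomorphic in $B_p\setminus\{p\}$ with poles of bounded order at $p$, with the following property. Each point of $B_p\setminus\{p\}$ is the center of a chart in which, for compact sets $K\subset\operatorname{int}K'$ and large $n$,*
$$\sup_K\|Y_n\|\le1+2\sup_{K'}\|Z_n\|,\qquad\sup_K\|Z_n-Y_n\|=o\Big(1+\sup_{K'}\|Y_n\|\Big). \tag{5.4}$$

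*Proof.* By duality we may assume $p\notin\mathbb C^-$. Let $\zeta=k-p$, or $\zeta=-1/k$ if $p=\infty$.

*Step 1: a frame.* By Lemma 5.1(a), the labels occurring near $p$ are among three of the Jost lines. In $B_p\cap\mathbb C^+$ choose $V=(V_0,V_1,V_2)$ so that $V_0$ spans $W_0$, while $V_1$, $V_2$ and $V_1+V_2$ span these three lines. By Lemmas 2.1 and 2.2, we can do this with $V^{\pm1}$ and $V'$ bounded by a power of $1/|\zeta|$. Two cases need more care.

If $p=E$, the set of labels is invariant under $\iota$, so they all have the same sign. We let $V_1(z)$ span $\ell_\pm(z)$ for that sign and put $V_2(z)=V_1(\iota z)$. Then $V'V^{-1}$ is single-valued.

If $p\in\bar G$, Lemma 5.1(b) lets us take $V_1\in\ell_+(z_g)$ and $V_2\in\ell_-(z_g)$. On $G$, the only nonzero products are $\langle V_2,V_2\rangle$, $\langle V_1,V_0\rangle$ and its conjugate. They are meromorphic in $\zeta$ or $\zeta^{1/2}$, and the first is positive. Rescale $V_1,V_2$ by a common factor, and then rescale $V_0$, so that these products equal $1$. The Gram matrix of $V$ is then constant on $G\cap B_p$.

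For real or infinite $p$, set $V(k)=J(V(\bar k)^\dagger)^{-1}$ in the lower half-disc. In all cases, define
$$Z_n^0=\frac i{t_n}\,\partial_k(\Phi_nV)\,(\Phi_nV)^{-1}.$$

*Step 2: removal of the jump.* For nonreal $p$, take $Z_n=Z_n^0$. Otherwise, $Z_n^0$ has no jump across $G$, because the Gram matrix is constant. Across $\mathbb R\setminus\bar G$ its jump has the form $t_n^{-1}\Phi_nH\Phi_n^{-1}$, where $H$ is independent of $n$ and bounded by a power of $1/|\zeta|$.

By Lemma 2.1(b) and (c), for some fixed $r$, the product of $\zeta^r$ and the jump has $L^1(d\zeta)$ norm $O(1/t_n)$. Subtract from $Z_n^0$ the Cauchy integral of this product, multiplied by $\zeta^{-r}$, and call the result $Z_n$. It is holomorphic in the punctured disc, and $Z_n-Z_n^0$ is negligible on compact subsets.

For each $n$ we have $\|Z_n\|\le C_n|\zeta|^{-r'}/|\operatorname{Im}\zeta|$, with $r'$ independent of $n$. At infinity this follows from (2.4), the last assertion of Lemma 2.1, and Cauchy's estimate. The sub-mean value inequality for $\log\|Z_n\|$ on discs of radius $|\zeta|/2$ shows that the pole has order at most $r'+1$.

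*Step 3: comparison with $Y_n$.* In a chart with frame $v=(v_0,v_1,v_2)$, let $\psi_j=e^{it_nh_j}\Phi_nv_j$, and let $\psi_j^*$ be the rows of $(\psi_0,\psi_1,\psi_2)^{-1}$. Write $V'V^{-1}-v'v^{-1}=\sum c_{ij}v_iv_j^*$. Then
$$Z_n^0-Y_n=\frac i{t_n}\sum_j\psi_j'\psi_j^*+\frac i{t_n}\sum_{i,j}c_{ij}\Pi_{ij}. \tag{5.5}$$

Near almost every $k$, the sublevel sets of $\nu_k$ are constant in both frames $V$ and $v$. So $c_{ij}=0$ wherever $\operatorname{Im}h_i>\operatorname{Im}h_j$. By analyticity, (5.2) and Lemma 5.2, the terms $c_{ij}\Pi_{ij}$ with $i\ne j$ are bounded.

By Lemma 4.2, $|\psi_j|=e^{o(t_n)}$. Choose Euclidean orthonormal coordinates in which the entries of $\psi_j$ have equal moduli at the center. By the Poisson–Jensen formula, on a smaller disc the logarithmic derivative of each entry is $\sum_a(k-a)^{-1}+o(t_n)$, where the sum has $o(t_n)$ terms. Hence $|\psi_j'|/(t_n|\psi_j|)$ is negligible.

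Since $|\psi_j||\psi_j^*|=\|\Pi_{jj}\|$, relations (5.3) and (5.5) show that $\|Z_n-Y_n\|/(1+\|Y_n\|)$ is negligible.

*Step 4: the maximum principle.* Fix $0<\delta\le\frac12$ and consider the open set where $\|Z_n-Y_n\|>\delta(1+\|Y_n\|)$. Two points of one component can be joined within it by a polygonal path meeting $\mathbb R$ in finitely many points. By facts 1 and 3, the diameters of the components tend to zero uniformly.

Outside this set, and in particular on the boundaries of the components that meet $K$, we have $\|Z_n-Y_n\|\le\delta(1+\|Y_n\|)$ and $\|Y_n\|\le1+2\|Z_n\|$. The maximum principle in each component gives (5.4). ∎

**The limit $n\to\infty$.** Take the discs $B_p$ disjoint, and let $K_0$ be the complement of the concentric open discs of half the radius. Fix a finite cover of $K_0$ by compact subdiscs of charts, and let $L_n=1+\max_{K_0}\|Y_n\|$.

By the second inequality in (5.4), $Z_n/L_n$ is bounded on a circle about $p$ interior to $K_0$. The poles have bounded order, so $Z_n/L_n$ is locally bounded in the punctured disc inside that circle. By the first inequality, so is $Y_n/L_n$. Along a subsequence, $Y_n/L_n$ therefore converges locally uniformly on $\mathbb C\setminus\Sigma$. Near each $p$ the limit equals $\lim Z_n/L_n$. It is thus rational, with poles of bounded order in $\Sigma\cup\{\infty\}$.

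Suppose $L_n\to\infty$. The limit would then have norm $1$ somewhere on $K_0$. By Lemma 5.2 it would also vanish on a real interval, which is impossible. Hence $L_n$ is bounded, and along a subsequence $Y_n$ converges to a rational matrix $Y(0,0,k)$ with eigenvalues $y_j$.

Now let $q(x_n+\cdot,t_n+\cdot)\to\tilde q$, and let $\tilde\Phi$ be the normalized fundamental solution for $\tilde q$. Replacing $(x_n,t_n)$ by $(x_n+x,t_n+t)$ conjugates $Y_n$ by a matrix that tends to $\tilde\Phi(x,t,k)$. The argument above applies to the shifted sequence, with the same $\Sigma$ and the same bound on the orders. Hence
$$Y(x,t,k)=\tilde\Phi\,Y(0,0,k)\,\tilde\Phi^{-1}$$
is rational in $k$ for every $(x,t)$, and it satisfies the two Lax equations. This establishes Theorem 3. ∎

## 6. The explicit regions: proof of Theorem 4

**The eigenprojections.** Let $\Pi_j$ be the eigenprojections of $Y$. They are the branches of a meromorphic function $\Pi$ on the normalization of $\mathcal C_\xi$. They are holomorphic at the center of any chart, even one in $\Sigma$, because the holomorphic matrices $\Pi_{jj}$ converge on surrounding circles.

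In $\mathbb C^+$, $\Pi_0$ is the limit of $\Pi^W$. Thus $\tilde g=2(\Pi_0)_{00}-1$ obeys Lemma 2.1(b). On $\mathbb R\setminus(\bar G\cup\Sigma)$ the projections are $J$-orthogonal and $\Pi_0$ has negative range, so $\|\Pi_j\|\le C\|\Pi_0\|=C\tilde g$. Hence $\|\Pi_j\|/(1+k^2)$ is integrable there. It follows that $\Pi\,dk$ is holomorphic over $\mathbb R\setminus G$, endpoints included, and that $\Pi$ is bounded over $k=\infty$.

**The plane wave regions.** Let $\phi(z)=\operatorname{Im}(\xi z-z^2)$, and put
$$w=\tfrac12(\phi\circ\iota-\phi),\qquad S=-\tfrac12(\phi+\phi\circ\iota).$$
The sum of $\phi$ over the three roots of $\kappa(z)=k$ is $\operatorname{Im}\theta$, and $z_0=\bar z_g$ on $G$. These two facts give (3.3), with $w$ in place of $U$. So $w$ minimizes the quadratic functional
$$\tfrac12\int_D|\nabla w|^2+3\int_{\mathbb C^+}|\nabla S|^2-2\int_G\theta'f\,dk,\qquad f=w\circ z_g,$$
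among $\iota$-odd functions vanishing on $\partial D\setminus(\gamma\cup\iota\gamma)$. For admissible $U$, this functional takes the value $\mathcal E_\xi(U)$ at $U-U\circ\iota$.

On $\gamma$ we have $\sum a_j^2|z-\beta_j|^{-2}=1$, and so $z_{\min}<\operatorname{Re}z<z_{\max}$. If $\xi\ge2z_{\max}$, then $w>0$ on $\gamma$, and $U=[w]_+$ is an admissible minimizer. If $\xi\le2z_{\min}$, we take $U=-[-w]_+$. In both cases $\mathcal C_\xi$ is parametrized by
$$k=\kappa(z),\qquad y=(\xi-2z)/\kappa'(z).$$

All labels have the same sign. So $W_0,\ell_\pm(z),\ell_\pm(\iota z)$ give a chart at every point of $\mathbb C^+\setminus\{E\}$, and $\Pi$ has at most simple poles at $z_E$ and $\bar z_E$. Also $f\ne0$ on $G$. Hence $\kappa'\Pi$ is holomorphic for $z\ne\beta_1,\beta_2$.

At $z=\beta_j$, the matrix $\Pi$ is bounded and $\Pi\,\Pi_0=\Pi_0\,\Pi=0$. By Lemma 2.1(a), its upper left entry is $O(k^{-2})$ and the rest of its first column is $O(k^{-1})$. The first column of $\kappa'\Pi$ is therefore
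$$(1,\tilde m_-),\qquad\tilde m_-=i\sum_j\frac{c_j(x,t)}{z-\beta_j},\qquad\tilde q=c_1+c_2 .$$
The vectors $c_j$ are nonzero, since the three eigenvectors are independent.

In the Riccati equation $\partial_x\tilde m_-=\tilde q+(ik-\tilde q^\dagger\tilde m_-)\tilde m_-$, the double poles give $\tilde q^\dagger c_j=a_j^2$. The simple poles then give $\partial_xc_j=i\beta_jc_j$. Since $\beta_1\ne\beta_2$, it follows that $c_1^\dagger c_2=0$ and $|c_j|=a_j$. Equation (1.1) fixes the dependence on $t$, which proves (i).

**The cnoidal wave region.** In the passband regime,
$$4S^{\rm sc}=\operatorname{Im}\Big(\int_{k_4}^k(\xi\omega_1-\omega_2)\,dk-\theta\Big).$$
For every real $\xi$, the cubic numerator of $\xi\omega_1-\omega_2$ has a zero in each gap, so all its zeros are real. The rational function $\omega_2/\omega_1\sim2k$ therefore maps $\mathbb C^+$ into itself and increases between its poles. These poles lie in the gaps, and so $\xi_2<\xi_3$.

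For $\xi_2<\xi<\xi_3$, the third zero lies in $(k_2,k_3)$. The boundary value $f$ of $S^{\rm sc}$ then has exactly one critical point in each gap. Since $\xi\omega_1-\omega_2$ is positive on $(-\infty,k_1)$ and negative on $(k_4,\infty)$, we get $f>0$ on the first gap and $f<0$ on the second. The same reasoning applied to $\omega_1$ gives $\partial_\xi S^{\rm sc}>0$ in $\mathbb C^+$.

Define $U=[S^{\rm sc}]_+\circ\kappa$ on $D_1$ and $U=-[-S^{\rm sc}]_+\circ\kappa$ on $D_2$. This function is admissible, and it is a minimizer by (3.5). Hence $Q=\sigma^2$, and the roots are
$$y=0,\qquad y=\tfrac12\big(\theta'\pm(\xi\omega_1-\omega_2)\big).$$

Only two labels occur, and they coincide at finitely many points of $\mathbb C^+$. Each such point lies on $\Gamma$ for at most one $\xi$. Exclude these values. Then every nonreal point and every point of $G$ is the center of a chart.

The projection for the root $y=0$ is thus rational with no poles on the sphere, so it is independent of $k$. Letting $k\to\infty$ shows that it is the orthogonal projection onto a vector $(0,\mathbf e)$. The Lax equations imply that $\mathbf e^\dagger\tilde q=0$ and that this projection is constant in $(x,t)$. So $\tilde q$ is a constant unit vector times a solution $\psi$ of the scalar defocusing NLS equation.

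On the remaining $2\times2$ block, $L=\sqrt\Delta\,(2\Pi_0-I)$ is rational with no finite poles. It is therefore a quadratic polynomial with $L^2=\Delta I$, and it satisfies the Lax equations for $\psi$. These equations define the one-phase solutions with branch points $k_1,\dots,k_4$. Their classical integration [14, Ch. 5] gives the formula in (ii).

**The modulated genus-one region.** At $\xi=\xi_*$, the function $S^{\rm sc}$ vanishes at $E$. Its boundary value $\frac14(\xi_*-c-k)|\lambda|$ therefore changes sign, and does so once. So $S^{\rm sc}$ has two nodal domains, and $\sigma(E)\ne0$. Both domains are simply connected and omit $E$. Lifting each to $D$, with its gap interval on $\gamma$, gives a minimizer by (3.5).

As $\xi\to\xi_*$, we have $f_\xi\to f_{\xi_*}$ in $H^{1/2}$ and $\|Q\|_{L^1}$ stays bounded. Hence $P_1$ and $P_3$ stay bounded. Any limiting cubic has the root $y_0$ of $\mathcal C_{\xi_*}$, its algebraic conjugate, and the same trace. So the coefficients converge. Since $|f'_\xi|\le C|\Delta|^{-1/2}$, the functions $f_\xi$ converge uniformly.

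At $\xi_*$, the polynomial $\Delta^3QF^2$ vanishes on $\bar G$ only at the two extrema of $f$. For nearby $\xi$, the cubic thus has nonreal roots on $G$ outside small neighborhoods of these two points, and $f\ne0$ in those neighborhoods. It follows that there is no void, that both endpoints are branch points, and that $f$ has exactly one zero in $G$, at which the roots are distinct. In particular there are two cells, of opposite signs.

The zero set of $u\circ\kappa$ has no cycles, since every region reaches the boundary. If its vertices have degrees $d_v$, it therefore divides $D$ into at least $2+\sum(d_v-2)$ regions, and distinct sectors at a vertex belong to distinct regions.

For $\xi\ne\xi_*$, Lemma 5.1(a) now forces $Q$ to have a pole at $E$. By Hurwitz's theorem, $(k-E)Q$ has a simple zero $\alpha$ tending to $E$. Every zero of $Q$ of odd order in $\mathbb C^+$ lies on $\Gamma$ and gives two vertices in $D$. As there are only four regions, $\alpha$ is the only such zero.

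There is no branching over $G$, by (3.3) and the above. There is none over $\mathbb R\setminus\bar G$ or $\infty$, where all roots are real. So the three sheets are connected and there are six simple branch points. The Riemann–Hurwitz formula gives genus one. This establishes Theorem 4. ∎

## 7. Discussion and concluding remarks

The variational problem involves only $a_j$, $\beta_j$ and $\xi$. The mean intensity and the spectral curve on each ray are therefore the same for all perturbations satisfying (1.2), and in this sense the nonlinear stage of the counterflow instability is universal.

Theorem 4(ii) describes an effect with no scalar counterpart. The background has constant intensity and a rotating polarization, while the state left by the instability has locally constant polarization and periodic intensity. When $\beta_2-\beta_1$ is large, this intensity oscillates between approximately $(a_1-a_2)^2$ and $(a_1+a_2)^2$.

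Some questions are not settled here. The proof gives no rate of convergence, and it does not compute the phases of the local limits. Outside the regions of Theorem 4(i) and (ii), it does not decide which rays carry solitons. The local behavior on the ray $\xi_*$, where all four Jost lines meet at $E$, is not covered, and neither is the threshold between the two regimes.

## Appendix: uniform estimates

**Proof of Lemma 2.1.** *Global existence.* Write $q_j=(a_j+w_j)q_j^o/a_j$ and $\delta=\|q\|^2-\rho$. Then
$$iw_{j,t}+w_{j,xx}+2i\beta_jw_{j,x}=2\delta\,(a_j+w_j).$$
This system is locally well posed in $H^s$ for $s\ge1$, with persistence of regularity. It conserves
$$\int_{\mathbb R}\Big(\|w_x\|^2+\delta^2+2\sum_j\beta_j\operatorname{Im}(\bar w_jw_{j,x})\Big)dx.$$
Hence $\|w_x\|_2^2+\|\delta\|_2^2\le C(1+\|w\|_2^2)$. Also $\frac d{dt}\|w\|_2^2\le C\|\delta\|_2\|w\|_2$. Gronwall's inequality gives global existence.

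*Expansions.* For real $k$, both $m_-$ and $m_+^\dagger$ solve
$$m_x=q+ikm-(q^\dagger m)m$$
and the Riccati equation associated with $T$. The two equations have the usual common formal solution $\sum_{j\ge1}m_jk^{-j}$. Here $m_1=iq$, and $m_j$ is a nonzero multiple of $\partial_x^{j-1}q$ plus a polynomial in lower derivatives of $q$ and $\bar q$.

At $t=0$, each Weyl function equals its background value on one side of the perturbation, and there the series converges. For real $k$, the large linear terms of the Riccati equations are purely oscillatory. Gronwall's inequality thus propagates the expansion to any bounded set of $(x,t)$. At $t=0$ the same argument works for $\operatorname{Im}k\ge-1$, since we integrate in the stable direction. For $t>0$, the bound $|m_\pm|\le1$ and the Phragmén–Lindelöf principle extend the expansions to $\overline{\mathbb C^+}$.

*Uniformity.* For real $k$, the matrix $\Phi$ acts on the negative lines $\mathbb C(1,m)$ as a holomorphic self-map of the ball $|m|<1$. This map carries the values of $m_-$ and $m_+^\dagger$ at $(0,0)$ to their values at $(x,t)$. At $(0,0)$ both are $O(1/k)$, and their difference is $O(|k|^{-r})$ for every $r$. By Cauchy's estimate,
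$$|m_--m_+^\dagger|\le C_r(1+|k|)^{-r},\qquad k\in\mathbb R,$$
uniformly in $(x,t)$.

The function equal to $m_-(k)$ in $\mathbb C^+$ and to $m_+(\bar k)^\dagger$ in $\mathbb C^-$ is the Cauchy integral of this difference. So every $m_j$ is uniformly bounded, and by induction so is every derivative of $q$. The expansions in (a) follow too. The bounds on $A$ follow from
$$A_x=qm_+A,\qquad A_t=\big((iq_x-kq)m_+-iqq^\dagger\big)A,$$
whose coefficients are $O(1/k)$. The scalar $A_0$ is treated in the same way.

Since $g(iK)\to1$ uniformly as $K\to\infty$, the Schwarz–Pick lemma gives (b).

For (c), let the superscript $0$ denote the value at $(0,0)$. The quantity
$$\tau=\frac{(1-|m_+|^2)(1-|m_-|^2)}{|1-m_+m_-|^2}$$
is invariant under $J$-unitary maps, so it does not depend on $(x,t)$. Moreover,
$$\|\Phi^{\pm1}\|^2\le\frac{C}{(1-|m_-^0|^2)(1-|m_-|^2)},\qquad\operatorname{Re}g\ge\frac{\tau}{1-|m_-|^2}.$$
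The function $\tau(1-|m_-^0|^2)$ is positive off $\bar G$, tends to $1$ at infinity, and vanishes to at most finite order at the endpoints. This gives (c). ∎

**Proof of Lemma 5.2.** Write $t=t_n$. On the real axis $\Phi_n(v_0,v_1,v_2)$ is $J$-unitary, so
$$\|\Pi_{ij}\|\le C|\Phi_nv_0|^2=C\|\Pi_{00}\|. \tag{A.1}$$
In either half-disc, call $(i,j)$ *decaying* if $\operatorname{Im}h_i<\operatorname{Im}h_j$. For such pairs, $\operatorname{Im}(h_i-h_j)\le-2c_0|\operatorname{Im}k|$ with some $c_0>0$. The projection $\Pi^W(0,0,k)$ preserves the flag, so
$$\Pi_{00}=\Pi^W+\sum_{\text{decaying}}O(1)\,\Pi_{ij},\qquad\|\Pi^W\|\le C/|\operatorname{Im}k|. \tag{A.2}$$

Let $\varsigma=o(t)$ be a nonnegative bound for the error in (5.2). For real $s$ near the center and small fixed $d$, work in the rectangle $|\operatorname{Re}k-s|\le d$, $|\operatorname{Im}k|\le d/2$. Put
$$\chi=e^{-2\varsigma(k-s)^2/d^2},\qquad\Lambda=1+\max_{[s-d,s+d]}\|\chi\Pi_{00}\|.$$
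For a decaying pair and large $n$, the function $\|\chi\Pi_{ij}\|e^{c_0t|\operatorname{Im}k|}$ is at most $1$ on the nonreal sides of the half-rectangle. By (A.1) and the maximum principle,
$$\|\chi\Pi_{ij}\|\le C\Lambda e^{-c_0t|\operatorname{Im}k|}. \tag{A.3}$$

Now use (A.2) on the lines $|\operatorname{Im}k|=b/t$, with $b$ a large constant. The maximum principle between these lines gives $\Lambda\le Ct+C\Lambda e^{-c_0b}$, and so $\Lambda\le Ct$.

On the line $\operatorname{Re}k=s$ we have $|\chi|\ge1$. Hence (A.2) and (A.3) give $\|\Pi_{00}\|\le C/|\operatorname{Im}k|$ there. Since $s$ is arbitrary, the sub-mean value inequality for $\log\|\Pi_{00}\|$ shows that $\Pi_{00}$ is bounded near the center. Repeating (A.3) with a smaller $d$, for which now $\Lambda\le C$, bounds the decaying terms. Finally, (A.1) gives the bound on the real axis. ∎
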